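\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title{\textbf{Finite variation in Walsh's convergence theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Walsh, multiple ergodic averages along polynomial sequences in a nilpotent group converge in norm. We prove that they have bounded $r$-variation in norm for some finite $r$, so that they make only $O(\eps^{-r})$ jumps of size $\eps$. The same holds for generalized polynomial sequences in virtually nilpotent groups, and for the corresponding averages along the primes. The bounds are uniform in the action and in the coefficients of the sequences. The main step turns each of Walsh's reductions into an almost-orthogonality inequality between different scales.
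\end{abstract}

\section{Introduction}

Let $T$ be a probability-preserving action of a nilpotent group $G$ on $(X,\mu)$. Walsh~\cite{Walsh} proved that, for polynomial sequences $p_1,\ldots,p_k$ in $G$ and bounded functions $f_1,\ldots,f_k$, the averages
\[A_N:=\frac1N\sum_{n=1}^N\ \prod_{i=1}^k f_i\circ T^{p_i(n)}\]
converge in $L^2(\mu)$. Austin~\cite{Austin} gave a second proof using couplings. Here we bound the fluctuations of these averages. We do so for a larger class of sequences, and also for the averages over primes
\[A^{\bbP}_N:=\frac1{\pi(N)}\sum_{n\leq N,\ n\ \mathrm{prime}}\ \prod_{i=1}^k f_i\circ T^{p_i(n)}\qquad(N\geq2).\]

A \textbf{generalized polynomial} of \textbf{length} at most $L$ is a function $\bbZ\to\bbR$ given by an expression in the variable $n$ and real constants that uses at most $L$ additions, multiplications and integer parts. An example is $\lfloor\alpha n\lfloor\beta n^2\rfloor\rfloor$. A \textbf{generalized polynomial sequence} in $G$ of length at most $L$ is a sequence
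\[p(n)=g_1^{q_1(n)}\cdots g_L^{q_L(n)},\]
where $g_j\in G$ and the $q_j$ are integer-valued generalized polynomials of length at most $L$. The length places no restriction on the real constants or on the elements $g_j$.

\begin{thm}\label{thm:A}
Let $G$ be a finitely generated virtually nilpotent group, let $k,L\geq1$, and let $t,t_1,\ldots,t_k\in(1,\infty)$ satisfy $1/t=1/t_1+\cdots+1/t_k$. There are finite constants $r$ and $C$, depending only on these data, with the following property. For every measure-preserving action $T$ of $G$ on a $\sigma$-finite space $(X,\mu)$, all generalized polynomial sequences $p_1,\ldots,p_k$ of length at most $L$, all $f_i\in L^{t_i}(\mu)$ and all positive integers $N_0<N_1<\cdots$, one has
\[\Big(\sum_{j\geq1}\|A_{N_j}-A_{N_{j-1}}\|_t^r\Big)^{1/r}\leq C\prod_{i=1}^k\|f_i\|_{t_i}.\]
The same inequality holds for the averages $A_N^{\bbP}$. In particular, both sequences of averages converge in $L^t(\mu)$.
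\end{thm}

Walsh's theorem follows by taking $t=2$ and $t_i=2k$. His proof gives more than convergence: the averages are uniformly metastable. Theorem~\ref{thm:A} makes this polynomial. For normalized functions, among any disjoint intervals of times, at most $(C/\eps)^r$ contain two averages at distance $\eps$ or more. For ordinary polynomials our bounds are explicit. If $\mu$ is a probability measure, the $f_i$ take values in $[-1,1]$, and $(p_1,\ldots,p_k)$ has complexity at most $c$ in the sense of~\cite{Walsh,Austin}, then
\begin{equation}\label{eq:seven}
\sum_{j=1}^J\|A_{N_j}-A_{N_{j-1}}\|_1\leq 7J^{1-2^{-c}}.
\end{equation}

Earlier work has gone beyond Walsh's theorem in two directions. The first enlarges the class of averages. Zorin-Kranich~\cite{ZK} treated polynomial maps on amenable groups. Very recently Liu~\cite{Liu} proved $L^2$ convergence for generalized polynomial sequences in virtually nilpotent groups, along every F\o lner sequence in $\bbN$, by a qualitative argument. Convergence along the primes, for ordinary polynomials and commuting transformations, follows from Walsh's theorem and the comparison method of Frantzikinakis, Host and Kra~\cite{FHK}.

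The second direction is norm-variation. For the linear averages $p_i(n)=g_i^n$ with commuting $g_i$, such bounds were proved for $k=1$ in~\cite{JOR}, and Avigad and Rute~\cite{AR} asked about larger $k$. The cases $k=2$ and $k=3$ are in~\cite{DKST} and~\cite{DST}. Van Doorn, Durcik, Roos, Slav\'ikov\'a and Thiele~\cite{vD} have now settled every $k$, with $r>2^{k-1}$. The circle method gives pointwise variational estimates for certain polynomial averages, notably for commuting transformations and distinct degrees~\cite{KMT,KMPWW}.

Theorem~\ref{thm:A} gives a conclusion of the second kind for all the sequences considered by Liu. As far as I know, no finite variation exponent was previously available for general polynomials, even when $G$ is abelian, and the convergence along primes is new for generalized polynomials. We do not improve the exponent of~\cite{vD} in the commuting linear case, and we average only over initial intervals; see the closing remarks.

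We use Walsh's reduction, and his observation that a dual function formed at a long scale looks simpler at all shorter scales. Running his induction on subsets of $\bbZ$, in order to accommodate integer parts, is an idea found in~\cite{Liu}. Seeking a power saving in the number $J$ of scales follows~\cite{DKT,DST,vD}. The two new ingredients are Proposition~\ref{prop:step}, which bounds the variation for a system by that for its reductions, and Proposition~\ref{prop:base}, which bounds the fluctuations in density of a set defined by generalized polynomials. A reader interested only in~\eqref{eq:seven} needs just the definitions in Sections~\ref{subs:norms} and~\ref{subs:systems} and the short argument of Section~\ref{subs:dual}.

\section{Background}

\subsection{Measure spaces and norms}\label{subs:norms}

By multilinearity we may work with real-valued functions on $X$. Actions satisfy $T^{gh}=T^g\circ T^h$. We write $[N]:=\{1,\ldots,N\}$ and $\sfE_NF:=\frac1N\sum_{n\in[N]}F(n)$. Let
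\[\B:=\{f:\ \|f\|_1\leq1,\ \|f\|_\infty\leq1\}\qquad\hbox{and}\qquad\|f\|_*:=\sup_{g\in\B}\int fg\,\d\mu.\]
The set $\B$ is convex and lies in the unit ball of $L^2(\mu)$. It is preserved by the action and by multiplication by functions bounded by $1$. We have $\|f\|_*\leq\|f\|_\infty$, and on a probability space $\|f\|_*=\|f\|_1$. For a sequence $F:\bbZ\to L^\infty(\mu)$, put
\[V_J(F):=\sup_{1\leq N_0\leq\cdots\leq N_J}\ \sum_{j=1}^J\|\sfE_{N_j}F-\sfE_{N_{j-1}}F\|_*.\]
For scalar sequences we use the same notation with the absolute value.

For $b:[N]\to\bbR$, extended by zero, the Gowers norms are given by
\[\|b\|_{U^s[N]}^{2^s}:=N^{-s-1}\sum_{n\in\bbZ,\ h\in\bbZ^s}\ \prod_{\omega\in\{0,1\}^s}b(n+\omega\cdot h),\]
with the usual conjugations if $b$ is complex. Other common normalizations differ from this by bounded factors. We always take $s\geq2$. Then the norm is unchanged on multiplying $b$ by a character of $\bbZ$, and one has $\|b\|_{U^s[N]}\ll_s\|b\|_{U^{s+1}[N]}$ and $\|b\|_\infty\leq N\|b\|_{U^s[N]}$. Also
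\begin{equation}\label{eq:gowers}
\|b\|_{U^{s+1}[N]}^{2^{s+1}}=\frac1N\sum_{|m|<N}\|\Delta_mb\|_{U^s[N]}^{2^s},\qquad\Delta_mb(n):=b(n)b(n+m).
\end{equation}

These norms are needed only for the primes. Let $\Lambda$ be the von Mangoldt function. For $z\geq2$, let $W$ be the product of the primes up to $z$, and let $\nu_z(n):=\frac{W}{\varphi(W)}1_{\gcd(n,W)=1}$.

\begin{thm}[\cite{Leng,TT,KMTT}]\label{thm:primes}
For each $s$ there is $c_s\in(0,1]$ such that, for every $B$,
\[\|\Lambda-\nu_z\|_{U^s[N]}\ll_{s,B}z^{-c_s}\qquad\hbox{whenever }2\leq z\leq(\log N)^B.\]
\end{thm}

This combines two known estimates. For a cutoff of the form $Z=\exp((\log N)^{c})$, the norm of $\Lambda-\nu_Z$ decays faster than every power of $\log N$. This is due to Leng~\cite[Section 5]{Leng}, the correction for a Siegel zero being controlled by~\cite[Section 2]{TT} and Siegel's theorem. The norm of $\nu_Z-\nu_z$ is $O(z^{-c_s})$ by~\cite[Lemma 4.5]{KMTT}.

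\subsection{Nilmanifolds of unitriangular matrices}\label{subs:nil}

Let $U_D$ be the group of real upper unitriangular $D\times D$ matrices, and let $\Gamma=\Gamma_D$ be its subgroup of integer matrices. Let $U_D^\circ$ be the set of elements whose entries above the diagonal lie in $[0,1)$. Solving for one superdiagonal at a time shows that each $g\in U_D$ is uniquely of the form $\{g\}\gamma$ with $\{g\}\in U_D^\circ$ and $\gamma\in\Gamma$.

Fix $D$ and $d$. Implied constants in this subsection may depend on them. Call a sequence in $U_D$ \textbf{adapted} if its $(a,b)$ entry is a real polynomial of degree at most $d(b-a)$ whenever $a<b$. The adapted sequences form a group containing the constants. They are the polynomial sequences of Green and Tao~\cite{GT} for the filtration whose $i$th term consists of the matrices with vanishing $(a,b)$ entry for $0<d(b-a)<i$.

Let $M\geq2$. A closed connected subgroup $H\leq U_D$, of dimension $\ell$, is \textbf{$M$-rational} if its Lie algebra has a basis of matrices with rational entries of height at most $M$. By~\cite[Proposition A.10]{GT}, the nilmanifold $Y_H:=H/(H\cap\Gamma)$ then has an $M^{O(1)}$-rational Mal'cev basis $X_1,\ldots,X_\ell$ for the induced filtration, consisting of matrices with entries of height $M^{O(1)}$. We fix such a basis and give $Y_H$ the associated metric. The entries of
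\[\psi(y):=\exp(y_1X_1)\cdots\exp(y_\ell X_\ell)\]
are polynomials of degree $O(1)$ with coefficients of size $M^{O(1)}$. This map identifies $[0,1)^\ell$ with $Y_H$, and Lebesgue measure with Haar measure. On bounded sets it distorts distances by a factor at most $M^{O(1)}$~\cite[Lemma A.4]{GT}. Consequently, for each cube $Q\subseteq[0,1)^\ell$ of side $1/R$ there is a function $\chi_Q$ on $Y_H$ with
\begin{equation}\label{eq:bump}
0\leq\chi_Q\leq1_Q,\qquad\int\chi_Q\geq(1-1/R)R^{-\ell},\qquad\|\chi_Q\|_{\mathrm{Lip}}\leq(MR)^{O(1)}.
\end{equation}
Indeed, one can truncate a large multiple of the distance to $Y_H\setminus Q$. The Lipschitz norm includes the supremum norm, and we regard functions on $Y_H$ also as functions on $H$.

A sequence $h$ in $H$ is \textbf{totally $\delta$-equidistributed on $[N]$} if, for every Lipschitz $\chi$ on $Y_H$, the mean of $\chi(h(n))$ over any arithmetic progression in $[N]$ with at least $\delta N$ terms is within $\delta\|\chi\|_{\mathrm{Lip}}$ of $\int\chi$. We need the following result only in one variable, the case unaffected by the erratum to~\cite{GT}.

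\begin{thm}[{\cite[Proposition 9.2 and Appendix A]{GT}}]\label{thm:GT}
Let $H$ be $M$-rational and $0<\delta<1/M$. Suppose that an adapted sequence $h$ in $H$ is not totally $\delta$-equidistributed on $[N]$. Then $h=\eps'h'\gamma$ for adapted sequences with the following properties, for some $M_1\leq\delta^{-O(1)}$:
\begin{itemize}
\item the entries of $\eps'(n)$ are bounded by $M_1$ for $n\in[N]$;
\item $h'$ takes values in an $M_1$-rational subgroup of smaller dimension than $H$;
\item each $\gamma(n)$ has a power in $\Gamma$ with exponent in $[1,M_1]$, and $\gamma(n)\Gamma$ is periodic with period at most $M_1$.
\end{itemize}
\end{thm}

On each residue class $a$ modulo that period, $\{\gamma(n)\}$ is a constant matrix $\gamma_a$. The formula $\gamma=\exp(j^{-1}\log\gamma^j)$ shows that its entries are rationals of height $\delta^{-O(1)}$. On that class,
\begin{equation}\label{eq:factor}
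h(n)\Gamma=(\eps'(n)\gamma_a)\,(\gamma_a^{-1}h'(n)\gamma_a)\,\Gamma.
\end{equation}
Both factors are adapted, the first is bounded by $\delta^{-O(1)}$ on $[N]$, and the second lies in a $\delta^{-O(1)}$-rational subgroup of smaller dimension than $H$.

\begin{thm}[{\cite[Lemma B.5]{LSS}}]\label{thm:LSS}
There is $s=s(D,d)$ for which the following holds. Let $h$ be an adapted sequence in an $M$-rational subgroup $H$, let $\chi:Y_H\to[0,1]$ have Lipschitz norm at most $M$, and let $b:[N]\to\mathbb{C}$ be bounded by $1$. If $|\sfE_N(b\cdot\chi(h))|\geq1/M$, then $\|b\|_{U^s[N]}\geq M^{-O(1)}$.
\end{thm}

The conclusion also holds if $|\sfE_N(b1_P\cdot\chi(h))|\geq1/M$ for some arithmetic progression $P\subseteq[N]$. To see this, convolve $1_P$ with the uniform measure on a progression that starts at $0$, has the same step, and has $\lceil N/(4M)\rceil$ terms. This changes at most $N/(2M)$ values. By Cauchy--Schwarz and Plancherel, the Fourier transform of the result has $L^1$ norm at most $2\sqrt M$. So the theorem applies, with $4M^2$ in place of $M$, to the product of $b$ and some character.

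\subsection{Finite-complexity systems on subsets of the integers}\label{subs:systems}

A set $E\subseteq\bbZ$ has \textbf{length} at most $L$ if $1_E$ is a generalized polynomial of length at most $L$. Translates, complements and pairwise intersections of such sets have length $O(L+1)$.

Let $G$ be any group. A \textbf{$G$-system} is a tuple $\bp=(E;p_1,\ldots,p_k)$, where $k\geq0$, $E\subseteq\bbZ$ and $p_i:E\to G$. We always put $p_0:=e$. For $k\geq1$ and $m\in\bbZ$, its \textbf{$m$-reduction} is
\[\bp_m^*:=\big(E\cap(E-m);\ p_1,\ldots,p_{k-1},\langle p_k|p_0\rangle_m,\ldots,\langle p_k|p_{k-1}\rangle_m\big),\]
where, in the notation of~\cite{Austin},
\[\langle p|p'\rangle_m(n):=p'(n+m)p(n+m)^{-1}p(n).\]
To \textbf{tidy} a system is to apply finitely many operations of two kinds: re-ordering $p_1,\ldots,p_k$, and deleting an entry $p_i$ with $i\geq1$ that equals $gp_j$ for some constant $g\in G$ and some $j\neq i$, possibly $j=0$.

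\begin{dfn}
A system has \textbf{$K$-complexity} $0$ if its domain has length at most $K$ and it can be tidied so that $k=0$. For $c\geq1$, it has $K$-complexity at most $c$ if it has $K$-complexity at most $c-1$, or if it can be tidied so that $k\geq1$ and the following holds: for each $m$, the domain of the $m$-reduction can be partitioned into at most $K$ sets, on each of which that reduction has $K$-complexity at most $c-1$.

\textbf{Ordinary complexity} is defined in the same way, with all domains equal to $\bbZ$ and no partitioning.
\end{dfn}

Ordinary complexity is at most the complexity used in~\cite{Austin}, since tidying includes the removal of duplicates. It is finite for polynomial sequences in nilpotent groups~\cite[Theorem 4.2]{Walsh}. We need an analog for generalized polynomials that is uniform in their coefficients. Compare~\cite{ZK} for the use of a filtration, and~\cite{Liu} for a local version of Walsh's bound.

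The \textbf{degree} of an expression is defined recursively. Constants have degree $0$ and $n$ has degree $1$. Degrees add under multiplication, a sum has the larger of the two degrees, and integer parts do not change the degree. When we bound both the length and the degree of a generalized polynomial, one expression must satisfy both bounds. A negative bound on the degree means that the function is zero.

\begin{lem}\label{lem:diff}
Let $q$ have length at most $L$ and degree at most $d$, and let $m\in\bbZ$. Then $\bbZ$ can be partitioned into at most $2^L$ sets of length $O_L(1)$, on each of which $\partial q(n):=q(n+m)-q(n)$ agrees with a generalized polynomial of length $O_L(1)$ and degree at most $d-1$.
\end{lem}

\begin{proof}
For each subexpression $\lfloor u\rfloor$ of $q$, the carry $\partial\lfloor u\rfloor-\lfloor\partial u\rfloor$ is a $\{0,1\}$-valued generalized polynomial of length $O_L(1)$. Partition $\bbZ$ according to the values of all the carries, fix a cell, and induct on subexpressions. Those of degree $0$ are constant, and $\partial n=m$. Sums are immediate, and $\partial(uv)=(\partial u)\,v(\cdot+m)+u\,\partial v$ handles products. If $u$ has positive degree, then $\partial\lfloor u\rfloor$ equals $\lfloor\partial u\rfloor$ plus a constant on the cell, which has the required form.
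\end{proof}

\begin{prop}\label{prop:complexity}
Let $G\leq\Gamma_D$, and let $\bp=(E;p_1,\ldots,p_k)$ be a $G$-system. Suppose that $E$ has length at most $L$, and that the matrix entries of each $p_i$ agree on $E$ with generalized polynomials of length at most $L$. Then $\bp$ has $K$-complexity at most $c$, where $K$ and $c$ depend only on $D$, $k$ and $L$.
\end{prop}

\begin{proof}
Put $d:=L+1$ and $\lambda:=dD$. We first describe a combinatorial game, and then show that its moves can be followed by reductions.

\medskip
\emph{Step 1.}\quad A position is a finite set of words of length $\lambda$ over an infinite alphabet. Write $|u\wedge w|$ for the length of the longest common prefix of two words. A \emph{move at $w$} deletes $w$ and, for each remaining word $u$, adds a word $u'$. This word keeps the first $|u\wedge w|+1$ letters of $u$ and continues with letters used nowhere else. If $|u\wedge w|+1=\lambda$, then $u'=u$ and nothing is added.

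Let $S(u,v)$ be the set of current words that share their first $v$ letters with $u$. We claim that $S(u,v)$ can be reduced to $\{u\}$ by finitely many moves, each made at a word of $S(u,v)\setminus\{u\}$.

This is trivial for $v=\lambda$, and we use downward induction on $v$. Consider a move at some $w\in S(u,v)$. If $x\notin S(u,v)$, then $x'$ keeps the first letter at which $x$ differs from $w$, so $x'\notin S(u,v)$. If $x\in S(u,v)$, then $x'$ keeps the first $v+1$ letters of $x$. So such moves never enlarge the set of letters occurring at place $v+1$ in $S(u,v)$. If some $w\in S(u,v)$ differs from $u$ at that place, use the inductive hypothesis to reduce $S(w,v+1)$ to $\{w\}$, and then move at $w$. This removes one letter from that set. After finitely many repetitions $S(u,v)=S(u,v+1)$, and the inductive hypothesis completes the proof of the claim.

Start with $k+1$ words having distinct first letters, and call one of them $o$. The claim for $S(o,0)$ gives a sequence of moves, none at $o$, that ends in the position $\{o\}$. Fix this sequence, and let $c$ be its length. It depends only on $k$ and $\lambda$.

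\medskip
\emph{Step 2.}\quad For $v\geq0$, let $\G_v(L')$ be the set of maps $\bbZ\to U_D$ whose $(a,b)$ entry, for each $a<b$, has length at most $L'$ and degree at most $d(b-a)-v$. These sets decrease as $v$ increases, and $\G_\lambda(L')$ contains only the identity. By matrix multiplication and the formula $x^{-1}=\sum_{j<D}(1-x)^j$, products and inverses of members of $\G_v(L')$ lie in $\G_v(O_{D,L'}(1))$. If $x\in\G_v(L')$, then Lemma~\ref{lem:diff} shows that
\begin{equation}\label{eq:deriv}
x(n+m)x(n)^{-1}=1+(x(n+m)-x(n))\,x(n)^{-1}
\end{equation}
agrees with a member of $\G_{v+1}(O_{D,L'}(1))$ on each cell of a partition of $\bbZ$ into $O_{D,L'}(1)$ sets of length $O_{D,L'}(1)$.

Say that a system \emph{$L'$-fits} a position if its domain has length at most $L'$ and its entries, including $p_o=e$, are indexed by the words in such a way that each $p_up_w^{-1}$ agrees on the domain with a member of $\G_{|u\wedge w|}(L')$. An expression of length at most $L$ has degree at most $d$, so $\bp$ fits the initial position with $L'=O_{D,L}(1)$.

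Suppose that a system $L'$-fits a position and that the next move is at $w$. Put $p_w$ last, form any $m$-reduction, and set $p_{u'}:=\langle p_w|p_u\rangle_m$. On the new domain,
\[p_{u'}(n)p_u(n)^{-1}=x(n+m)x(n)^{-1},\qquad\hbox{where }x=p_up_w^{-1}.\]
Apply~\eqref{eq:deriv} for every $u$ and take a common refinement. This partitions the new domain into boundedly many sets of bounded length. On each of them, $p_{u'}p_u^{-1}$ agrees with a member of $\G_{|u\wedge w|+1}(L'')$, with $L''$ bounded. If $|u\wedge w|+1=\lambda$, the new entry is a duplicate and we delete it. For distinct old words $u_1,u_2$, the use of new letters gives
\begin{align*}
|u_1'\wedge u_2|&=\min\{|u_1'\wedge u_1|,\ |u_1\wedge u_2|\},\\
|u_1'\wedge u_2'|&=\min\{|u_1'\wedge u_1|,\ |u_1\wedge u_2|,\ |u_2\wedge u_2'|\}.
\end{align*}
Closure under products and inverses now shows that, on each cell, the reduction fits the new position. All the bounds depend only on $D$, $L'$ and the number of words. After $c$ moves only $p_o$ remains, which proves the proposition.
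\end{proof}

Given an action of $G$ and a $G$-system $\bp$, let $\F(\bp)$ be the set of all sequences
\begin{equation}\label{eq:F}
F(n)=1_E(n)\prod_{i=0}^kf_i\circ T^{p_i(n)},\qquad\|f_0\|_\infty\leq1,\quad f_1,\ldots,f_k\in\B.
\end{equation}
Tidying $\bp$ can only enlarge this set, because a factor $f_i\circ T^{gp_j(n)}$ can be absorbed by replacing $f_j$ with $f_j\cdot(f_i\circ T^g)$. We will deduce Theorem~\ref{thm:A} from the next result, whose first part contains~\eqref{eq:seven} and is a quantitative form of~\cite[Theorem 2.2]{Austin}.

\begin{thm}\label{thm:B}
Let any group $G$ act on $(X,\mu)$ preserving the measure, let $\bp$ be a $G$-system, and let $F\in\F(\bp)$.
\begin{itemize}
\item[(a)] If $\bp$ has ordinary complexity at most $c$, then $V_J(F)\leq7J^{1-2^{-c}}$ for all $J\geq1$.
\item[(b)] If $\bp$ has $K$-complexity at most $c$, then
\begin{equation}\label{eq:two}
V_J(F)\leq CJ^{1-\theta}\qquad\hbox{and}\qquad\|\sfE_N(bF)\|_*\leq C\|b\|_{U^s[N]}^\theta
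\end{equation}
for all $J,N\geq1$ and all $b:[N]\to[-1,1]$. Here $C$, $s$ and $\theta\in(0,1]$ depend only on $K$ and $c$.
\end{itemize}
\end{thm}

\section{Starting the induction}

When the complexity is zero, $F(n)=1_E(n)f_0$. There is nothing to prove in part (a), but part (b) requires the following.

\begin{prop}\label{prop:base}
If $E$ has length at most $K$, then the scalar sequence $1_E$ satisfies both estimates~\eqref{eq:two}, with $C$, $s$ and $\theta$ depending only on $K$.
\end{prop}

We describe $E$ by an orbit on a nilmanifold, and then work downwards through the scales. While the orbit is equidistributed, the density of $E$ follows a function of bounded variation. Each failure of equidistribution lowers the dimension for all smaller scales at once.

\subsection{A uniform representation of generalized polynomials}

Call a subset of Euclidean space \textbf{$K$-semialgebraic} if it is a Boolean combination of at most $K$ polynomial inequalities of degree at most $K$. Call a function \textbf{$K$-piecewise polynomial} if its domain is partitioned into at most $K$ such sets, on each of which it is a polynomial of degree at most $K$. The coefficients are unrestricted.

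The next lemma is a variant of the representation theorem of Bergelson and Leibman~\cite{BL}. We include a proof because uniformity in the coefficients is essential. It uses a semidirect product with a space of polynomials, a familiar device in the theory of nilsequences.

\begin{lem}\label{lem:rep}
For each $L$ there is $K$ such that every generalized polynomial of length at most $L$ has the form $\Phi(n,\{g(n)\})$. Here $g:\bbZ\to U_D$ has polynomial entries of degree at most $K$, $D\leq K$, and $\Phi$ is $K$-piecewise polynomial on $\bbR\times U_D^\circ$.
\end{lem}

\begin{proof}
We induct on the expression; `bounded' means bounded in terms of $L$. Constants and $n$ have the stated form. The map $g\mapsto\{g\}$ respects block-diagonal sums, so boundedly many representations can be put on one group. This handles sums and products. It also reduces the case of an integer part to representing the fractional part of $\Phi(n,\{g(n)\})$ when $\Phi$ is a single polynomial.

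Write $g(n)=x\gamma$ with $x=\{g(n)\}$. Then
\[\Phi(n,x)=P_n(\gamma),\qquad\hbox{where }P_n(z):=\Phi(n,g(n)z^{-1}).\]
This $P_n$ is a polynomial of bounded degree in the entries $z_{ab}$, $a<b$, of $z\in U_D$. Its coefficients are polynomials of bounded degree in $n$. Give $z_{ab}$ the weight $b-a$. Let $\mathcal V$ be the span of the monomials up to some bounded weight, large enough that every $P_n$ lies in $\mathcal V$. Order these monomials by increasing weight, so that the first coordinate of an element of $\mathcal V$ is its value at the identity.

The formula $(\rho(g)P)(z):=P(zg)$ defines a representation of $U_D$ on $\mathcal V$. Its matrices are upper unitriangular, and their entries are fixed integer polynomials in the entries of $g$. Put
\[\tilde g(n):=\begin{pmatrix}\rho(g(n))&\rho(g(n))P_n\\0&1\end{pmatrix}.\]
This is a unitriangular matrix of bounded size whose entries are polynomials of bounded degree in $n$. Let $\beta\in\mathcal V$ be the last column of $\{\tilde g(n)\}$ with its final entry omitted. Since $\{\tilde g(n)\}$ is $\tilde g(n)$ times an integer unitriangular matrix, $\beta=\rho(g(n))(P_n+\xi)$ for some integer vector $\xi$. Hence
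\[\rho(x^{-1})\beta=\rho(\gamma)P_n+\rho(\gamma)\xi.\]
The first coordinate on the right is congruent to $P_n(\gamma)$ modulo $1$. The first coordinate on the left is a fixed polynomial in entries of $\{g(n)\}$ and $\{\tilde g(n)\}$, and these lie in $[0,1]$. That polynomial is therefore bounded, so its fractional part is piecewise polynomial with boundedly many pieces. The block-diagonal sum of $g$ and $\tilde g$ gives the required representation.
\end{proof}

\subsection{Densities at all scales}

Say that $w:\bbZ\to[0,1]$ is \textbf{$(\eta,B)$-regular} on an interval $I\subseteq\bbN$ if:
\begin{itemize}
\item[(i)] there is $\phi:I\to\bbR$, of total variation at most $B$, with $|\sfE_Nw-\phi(N)|\leq\eta$ for all $N\in I$;
\item[(ii)] $|\sfE_N(bw)|\leq\eta+B\|b\|_{U^s[N]}$ for all $N\in I$ and all $b:[N]\to[-1,1]$.
\end{itemize}
Here $s=s(D,d)$ comes from Theorem~\ref{thm:LSS}. When sequences are added, so are their parameters. If $\eta\leq1$ and $w$ is $(\eta,B)$-regular on two adjacent intervals, then it is $(\eta,2B+3)$-regular on their union. Every $w$ is $(0,N)$-regular on $[N]$.

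\begin{lem}\label{lem:regular}
Fix $D,d,K$, and let $S\subseteq\bbR\times U_D^\circ$ be $K$-semialgebraic. Let $M\geq2$ and $N_*\geq1$. Suppose that $P$ is a residue class of modulus $q\leq M$, that $h$ is an adapted sequence in an $M$-rational subgroup $H$, and that $\eps$ is an adapted sequence whose entries are bounded by $M$ on $[N_*]$. Then
\[w(n):=1_P(n)\,1_S(n,\{\eps(n)h(n)\})\]
is $(1/M,M^{O(1)})$-regular on $[N_*]$, with an exponent depending only on $D$, $d$ and $K$.
\end{lem}

\begin{proof}
We induct on $\ell=\dim H$.

\medskip
\emph{Step 1.}\quad Let $y(n)\in[0,1)^\ell$ be the coordinates of the image of $h(n)$ in $Y_H$. For $n\in[N_*]$ we have $\{\eps(n)h(n)\}=\eps(n)\psi(y(n))\gamma$ for some $\gamma\in\Gamma$ with entries bounded by $M^{O(1)}$. Extend the polynomial $\eps$ to real arguments, and let $\Omega$ be the union, over all $\gamma\in\Gamma$ obeying that bound, of the sets
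\[\{(\tau,y)\in\bbR\times[0,1)^\ell:\ (\tau,\eps(\tau)\psi(y)\gamma)\in S\}.\]
Since $S\subseteq\bbR\times U_D^\circ$, we have $w(n)=1_P(n)1_\Omega(n,y(n))$ on $[N_*]$.

The set $\Omega$ is defined by $M^{O(1)}$ polynomial inequalities of degree $O(1)$. This has two consequences. First, $1_\Omega$ has variation $M^{O(1)}$ along every line, so the function
\[\phi(N):=\frac1q\int_0^1\int_{[0,1)^\ell}1_\Omega(N\tau,y)\,\d y\,\d\tau\]
has total variation $M^{O(1)}$.

Secondly, cut $(0,N]\times[0,1)^\ell$ into $R^{\ell+1}$ cells $I\times Q$ by dividing each side into $R$ equal parts. Then at most a proportion $M^{O(1)}/R$ of the cells meet both $\Omega$ and its complement. Indeed, such a cell meets the zero set of one of the nonzero defining polynomials. After rescaling to the unit cube, we may apply Wongkew's theorem~\cite{Wongkew}: the $\rho$-neighbourhood of the zero set of a nonzero polynomial meets the unit cube in volume $O(\rho)$, with a constant depending only on the degree and the dimension.

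\medskip
\emph{Step 2.}\quad Suppose that $1/\delta<N\leq N_*$ and that $h$ is totally $\delta$-equidistributed on $[N]$, where $\delta<1/M$ will be chosen shortly. Using~\eqref{eq:bump}, define
\[\Psi_-:=\sum_{I\times Q\subseteq\Omega}1_I\otimes\chi_Q,\qquad\Psi_+:=1-\sum_{(I\times Q)\cap\Omega=\emptyset}1_I\otimes\chi_Q.\]
On $(0,N]\times[0,1)^\ell$ we have $\Psi_-\leq1_\Omega\leq\Psi_+$, and the mean of $\Psi_+-\Psi_-$ is at most $M^{O(1)}/R$. Choose $R=M^{O(1)}$ so that this is at most $1/(8M)$. Let $w_\pm(n):=1_P(n)\Psi_\pm(n,y(n))$, so that $w_-\leq w\leq w_+$ on $[N]$.

For every cell,
\[\frac1N\sum_{n\in P\cap I}\chi_Q(h(n))=\frac1{qR}\int\chi_Q+O(\delta M^{O(1)}).\]
This follows from equidistribution if $|P\cap I|\geq\delta N$, and otherwise both main terms are $O(\delta)$. Also $\sfE_N1_P=1/q+O(\delta)$. There are $M^{O(1)}$ cells, so we can fix $\delta=M^{-O(1)}$, independently of $N$, such that these errors total at most $1/(8M)$. Then both $\sfE_Nw_\pm$ lie within $1/(4M)$ of $\phi(N)$. Therefore
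\[|\sfE_Nw-\phi(N)|\leq\frac1{4M}\qquad\hbox{and}\qquad\sfE_N|w-w_-|\leq\frac1{2M}.\]

Now suppose that $|b|\leq1$ and $|\sfE_N(bw)|>1/M$. Then $|\sfE_N(bw_-)|>1/(2M)$, so some cell satisfies $|\sfE_N(b1_{P\cap I}\cdot\chi_Q(h))|\geq M^{-O(1)}$. Theorem~\ref{thm:LSS} and the comment after it give $\|b\|_{U^s[N]}\geq M^{-O(1)}$. Thus the inequalities in (i) and (ii) both hold at $N$, with parameters $(1/M,M^{O(1)})$.

\medskip
\emph{Step 3.}\quad Let $N'$ be the largest $N\leq N_*$ for which $h$ is not totally $\delta$-equidistributed on $[N]$, and put $N':=0$ if there is none. By Step 2, and the trivial bound for $N\leq1/\delta$, the sequence $w$ is $(1/M,M^{O(1)})$-regular on $(N',N_*]$. If $N'=0$, we are done. This is always so when $\ell=0$.

Otherwise apply Theorem~\ref{thm:GT} on $[N']$. By~\eqref{eq:factor}, $w$ is a sum of at most $M_1=M^{O(1)}$ sequences of the kind in the lemma. They have the same $D$, $d$ and $S$, subgroups of smaller dimension, $N'$ in place of $N_*$, and some $M_2=M^{O(1)}$ in place of $M$. We may take $M_2\geq MM_1$. By induction each summand is $(1/M_2,M_2^{O(1)})$-regular on $[N']$, so $w$ is $(1/M,M^{O(1)})$-regular there. Joining the two intervals completes the proof.
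\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
By Lemma~\ref{lem:rep}, $1_E(n)=1_S(n,\{g(n)\})$, where $g$ is adapted for some $D,d=O_K(1)$ and $S$ is $O_K(1)$-semialgebraic. Apply Lemma~\ref{lem:regular} with $H=U_D$, $h=g$, $P=\bbZ$, $\eps$ the identity, and $N_*$ arbitrary. For some $B=O_K(1)$ and every $M\geq2$, we obtain
\[V_J(1_E)\leq2J/M+M^B\qquad\hbox{and}\qquad|\sfE_N(b1_E)|\leq1/M+M^B\|b\|_{U^s[N]}.\]
Let $\theta:=1/(B+1)$. Take $M=2J^\theta$ in the first inequality and, if $b\neq0$, take $M=2\|b\|_{U^s[N]}^{-\theta}$ in the second.
\end{proof}

\section{Completing the induction}

\subsection{Almost orthogonality of dual functions}\label{subs:dual}

Fix a system $\bp$ with $k\geq1$ and a sequence $F$ as in~\eqref{eq:F}. For $g\in\B$, define
\[g^{[n]}:=1_E(n)\Big(g\prod_{i=0}^{k-1}f_i\circ T^{p_i(n)}\Big)\circ T^{p_k(n)^{-1}}.\]
This function lies in $\B$, and the invariance of $\mu$ gives
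\begin{equation}\label{eq:dual}
\int gF(n)\,\d\mu=\langle f_k,g^{[n]}\rangle.
\end{equation}
The next identity is the algebraic fact behind Walsh's reducible functions and Austin's basic functions; see also~\cite[Lemma 3.1]{Liu}.

\begin{lem}\label{lem:identity}
For every $g\in\B$ and $m\in\bbZ$ there is $F_{g,m}\in\F(\bp_m^*)$ such that
\[\langle h^{[n]},g^{[n+m]}\rangle=\int hF_{g,m}(n)\,\d\mu\qquad\hbox{for all }h\in\B\hbox{ and }n\in\bbZ.\]
\end{lem}

\begin{proof}
The inner product vanishes unless $n\in E\cap(E-m)$. For such $n$, composing its integrand with $T^{p_k(n)}$ gives the identity with
\[F_{g,m}(n)=\prod_{i=0}^{k-1}\big(f_i\circ T^{p_i(n)}\big)\cdot\big((gf_0)\circ T^{\langle p_k|p_0\rangle_m(n)}\big)\cdot\prod_{i=1}^{k-1}\big(f_i\circ T^{\langle p_k|p_i\rangle_m(n)}\big).\qedhere\]
\end{proof}

What matters is that $F_{g,m}$ does not depend on $h$. Because of this, one variation bound for $F_{g,m}$ controls the interaction of a given scale with all the earlier scales together.

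\begin{prop}\label{prop:step}
For every $J\geq1$,
\[V_J(F)^2\leq20J+4J\sup_{g\in\B,\ m\in\bbZ}V_J(F_{g,m}).\]
\end{prop}

\begin{proof}
Call the supremum $V'$. Fix $N_0\leq\cdots\leq N_J$ and $g_1,\ldots,g_J\in\B$, and let
\[\sigma_j:=\frac{1_{[N_j]}}{N_j}-\frac{1_{[N_{j-1}]}}{N_{j-1}},\qquad u_j:=\sum_n\sigma_j(n)g_j^{[n]}.\]
Direct calculation gives
\begin{equation}\label{eq:sigma}
\|\sigma_j\|_{\ell^1}=\frac{2(N_j-N_{j-1})}{N_j}\leq2,\qquad\|\sigma_j(\cdot+n)-\sigma_j\|_{\ell^1}\leq\frac{4|n|}{N_{j-1}}.
\end{equation}
In particular $\|u_j\|_2\leq2$. By~\eqref{eq:dual},
\begin{equation}\label{eq:CS}
\sum_{j=1}^J\int g_j\,(\sfE_{N_j}F-\sfE_{N_{j-1}}F)\,\d\mu=\Big\langle f_k,\sum_{j=1}^Ju_j\Big\rangle\leq\Big\|\sum_{j=1}^Ju_j\Big\|_2.
\end{equation}

For $i<j$, Lemma~\ref{lem:identity} gives
\[\langle u_i,u_j\rangle=\sum_{n,m}\sigma_i(n)\sigma_j(n+m)\int g_iF_{g_j,m}(n)\,\d\mu.\]
The integrals are bounded by $1$, and $\sigma_i$ is supported on $[N_i]$. So, by~\eqref{eq:sigma}, replacing $\sigma_j(n+m)$ with $\sigma_j(m)$ changes this sum by at most
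\[\|\sigma_i\|_{\ell^1}\cdot\frac{4N_i}{N_{j-1}}=\frac{8(N_i-N_{i-1})}{N_{j-1}}.\]
For fixed $j$ these errors telescope, and their sum over $i<j$ is at most $8$. Therefore
\[\sum_{i<j}\langle u_i,u_j\rangle\leq8+\sum_m|\sigma_j(m)|\sum_{i<j}\big\|\sfE_{N_i}F_{g_j,m}-\sfE_{N_{i-1}}F_{g_j,m}\big\|_*\leq8+2V'.\]
It follows that $\|\sum_ju_j\|_2^2\leq4J+2J(8+2V')$. Insert this into~\eqref{eq:CS}, and take the supremum over the $g_j$ and $N_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We induct on $c$, first tidying $\bp$ as in the definition of complexity.

In part (a), $V_J(F)=0$ when $c=0$. For $c\geq1$, Proposition~\ref{prop:step} and the inductive hypothesis give
\[V_J(F)^2\leq20J+28J^{2-2^{1-c}}\leq49J^{2-2^{1-c}}.\]

In part (b), the case $c=0$ is Proposition~\ref{prop:base}. Suppose that $C,s,\theta$ work for $c-1$. After adjusting the constants, we need only consider the second alternative in the definition of $K$-complexity. Then each $F_{g,m}$ is a sum of at most $K$ sequences satisfying~\eqref{eq:two}. Proposition~\ref{prop:step} gives
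\[V_J(F)^2\leq(20+4KC)J^{2-\theta}.\]
For the other estimate, let $g\in\B$. By~\eqref{eq:dual} and Lemma~\ref{lem:identity},
\begin{align*}
\Big|\int g\,\sfE_N(bF)\,\d\mu\Big|^2&\leq\Big\|\frac1N\sum_nb(n)g^{[n]}\Big\|_2^2=\frac1N\sum_{|m|<N}\int g\,\sfE_N\big((\Delta_mb)F_{g,m}\big)\,\d\mu\\
&\leq\frac{KC}N\sum_{|m|<N}\|\Delta_mb\|_{U^s[N]}^\theta\leq2KC\|b\|_{U^{s+1}[N]}^{2\theta},
\end{align*}
where the last step uses H\"older's inequality and~\eqref{eq:gowers}. Thus~\eqref{eq:two} holds for complexity $c$ with $s+1$, $\theta/2$ and a new constant.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Implied constants may depend on $G$, $k$, $L$ and the exponents $t_i$. Let $F(n):=\prod_{i=1}^kf_i\circ T^{p_i(n)}$. In the first two steps we assume that every $f_i$ lies in $\B$.

\medskip
\emph{Step 1: the integers.}\quad The group $G$ has a torsion-free nilpotent normal subgroup $G'$ of some finite index $Q$, and $G'$ embeds in some $\Gamma_D$ (see~\cite{Segal}). As in~\cite{Liu}, we pass to this subgroup by partitioning $\bbZ$. Use the residues modulo $Q$ of all the exponents in $p_1,\ldots,p_k$. There are $O(1)$ cells, and they have length $O(1)$, because the indicator of $q(n)\equiv a$ is
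\[\lfloor(q(n)-a)/Q\rfloor-\lfloor(q(n)-a-1)/Q\rfloor.\]
On a cell, each factor $g^{q(n)}$ equals $g^a(g^Q)^{\lfloor q(n)/Q\rfloor}$ for a fixed $a$. Move the constants to the left by conjugation and absorb them into the $f_i$. We are left with generalized polynomial sequences in $G'$ of length $O(1)$. Their matrix entries have length $O(1)$, since $g^q=\sum_{j<D}\binom qj(g-1)^j$ in $\Gamma_D$. Apply Proposition~\ref{prop:complexity} and Theorem~\ref{thm:B} on each cell and sum. This shows that $F$ satisfies~\eqref{eq:two}, with $C$, $s$ and $\theta$ depending only on $G$, $k$ and $L$.

We may choose these constants to work also for every sequence $n\mapsto F(un+v)$ with $u,v\in\bbZ$, because this substitution leaves the lengths $O(L)$.

\medskip
\emph{Step 2: the primes.}\quad Let $\alpha:=c_s\theta$ and $2\leq z\leq\log N$. Put $z_i:=z^{2^i}$, and let $l$ be least with $z_l\geq(\log N)^{2/\alpha}$. Then $z_l\leq(\log N)^{4/\alpha}$. Write
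\[\Lambda-\nu_z=(\Lambda-\nu_{z_l})+\sum_{i<l}(\nu_{z_{i+1}}-\nu_{z_i}).\]
By Theorem~\ref{thm:primes}, the terms on the right have $U^s[N]$ norms $O(z_l^{-c_s})$ and $O(z_i^{-c_s})$ respectively. By Mertens' theorem they are bounded on $[N]$ by $O(\log N)$ and $O(\log z_i)$. Dividing by these bounds and applying the second estimate in~\eqref{eq:two}, we get
\[\|\sfE_N((\Lambda-\nu_z)F)\|_*\ll z_l^{-\alpha}\log N+\sum_{i<l}z_i^{-\alpha}\log z_i\ll z^{-\alpha/2}.\]
The prime number theorem gives $\|A_N^{\bbP}-\sfE_N(\Lambda F)\|_\infty\ll1/\log N$.

The period $W$ of $\nu_z$ is at most $4^z$. Put $F_a(n):=F(W(n-1)+a)$. Rounding $N$ down to a multiple of $W$ changes $\sfE_N(\nu_zF)$ by $O(W/N)$ in $L^\infty(\mu)$. So for all $N\geq16^z$,
\[\Big\|A_N^{\bbP}-\frac1{\varphi(W)}\sum_{a\in[W],\ \gcd(a,W)=1}\sfE_{\lfloor N/W\rfloor}F_a\Big\|_*\ll z^{-\alpha/2}.\]
By Step 1, $V_J(F_a)\ll J^{1-\theta}$ uniformly in $W$ and $a$. On the range $N\leq16^z$, the total variation of $A_N^{\bbP}$ in $L^\infty(\mu)$ is $O(z)$, since including the $i$th prime changes the average by at most $2/i$. At most one increment crosses between the two ranges. Hence
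\[\sum_{j=1}^J\|A^{\bbP}_{N_j}-A^{\bbP}_{N_{j-1}}\|_*\ll z+J^{1-\theta}+Jz^{-\alpha/2}.\]
Taking $z=2\sqrt J$ and decreasing $\theta$, we obtain the bound $O(J^{1-\theta})$ for the primes as well.

\medskip
\emph{Step 3: Lebesgue norms.}\quad Let $D_j$ be the $j$th increment of either sequence of averages. In both cases $D_j=\sum_n\sigma_j(n)F(n)$ for some weights with $\|\sigma_j\|_{\ell^1}\leq2$. If all the $f_i$ lie in $\B$, then so does $D_j/2$, and hence $\|D_j\|_2^2\leq2\|D_j\|_*$. The constants found so far do not depend on $\mu$, so we may rescale both the measure and the functions. This gives
\begin{equation}\label{eq:restricted}
\frac1J\sum_{j=1}^J\|D_j\|_2^2\ll J^{-\theta}\beta\prod_{i=1}^k\|f_i\|_\infty^2
\end{equation}
whenever each $f_i$ is supported on a set of measure at most $\beta$.

Now normalize $\|f_i\|_{t_i}=1$. Let $t_0$ be the exponent conjugate to $t$, and take any $g_1,\ldots,g_J$ with $\|g_j\|_{t_0}=1$. For $R\geq2$ and $a\in\bbZ$, put
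\[g_{j,a}:=g_j1_{\{R^a\leq|g_j|^{t_0}<R^{a+1}\}},\qquad f_{i,a}:=f_i1_{\{R^{a-1}\leq|f_i|^{t_i}<R^{a+2}\}},\]
and let $D_{j,a}$ be the increment formed from $f_{1,a},\ldots,f_{k,a}$. At each point, the difference
\[g_j\prod_{i=1}^kf_i\circ T^{p_i(n)}-\sum_ag_{j,a}\prod_{i=1}^kf_{i,a}\circ T^{p_i(n)}\]
either vanishes or equals its first term. In the latter case that term is a product $x_0x_1\cdots x_k$ in which two of the numbers $|x_i|^{t_i}$ differ by a factor at least $R$. Since $\sum_{i=0}^k1/t_i=1$, such a product is bounded by $R^{-\kappa}\sum_i|x_i|^{t_i}$, where $\kappa:=\min_{0\leq i\leq k}1/t_i$. Therefore
\[\int g_jD_j\,\d\mu=\sum_a\int g_{j,a}D_{j,a}\,\d\mu+O(R^{-\kappa}).\]

Let $m_a:=\sum_i\|f_{i,a}\|_{t_i}^{t_i}$ and $m_a':=\frac1J\sum_j\|g_{j,a}\|_{t_0}^{t_0}$, so that $\sum_am_a\leq3k$ and $\sum_am_a'=1$. Each $f_{i,a}$ is supported on a set of measure at most $R^{1-a}m_a$. From~\eqref{eq:restricted} and the definition of $g_{j,a}$,
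\[\frac1J\sum_j\|D_{j,a}\|_2^2\ll J^{-\theta}R^{1-a+2(a+2)/t}m_a,\qquad\frac1J\sum_j\|g_{j,a}\|_2^2\leq R^{-a+2(a+1)/t_0}m_a'.\]
The two exponents of $R$ sum to $1+4/t+2/t_0\leq5$. Cauchy--Schwarz, first on $X\times[J]$ and then in $a$, yields
\[\frac1J\sum_{j=1}^J\int g_jD_j\,\d\mu\ll J^{-\theta/2}R^{5/2}+R^{-\kappa}.\]
Choose $R=2J^{\theta/10}$ and take the supremum over the $g_j$. With $\theta':=\kappa\theta/10$, we conclude that
\begin{equation}\label{eq:power}
\sum_{j=1}^J\|D_j\|_t\ll J^{1-\theta'}.
\end{equation}

\medskip
\emph{Step 4: variation.}\quad Given any finite increasing sequence of times, list the norms $\|D_j\|_t$ in decreasing order as $d_1\geq d_2\geq\cdots$. The $J$ largest increments are among the increments of a subsequence with at most $2J$ terms. So~\eqref{eq:power} gives $Jd_J\ll J^{1-\theta'}$. It follows that $\sum_Jd_J^r\ll1$ for $r=2/\theta'$, as required.
\end{proof}

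\begin{rmks}
\emph{1.}\quad Suppose that $p_i(n)=g_i^n$ with commuting $g_i$. Every reduction can then be tidied to $(p_1,\ldots,p_{k-1})$, so Theorem~\ref{thm:B}(a) applies with $c=k$. Together with Steps 3 and 4, this gives a short proof that these averages have a finite variation exponent, though a larger one than in~\cite{vD}. It is conjectured in~\cite{DST} that $r=2$ is admissible there. Our argument halves the saving at each reduction, and I do not know whether the exponent in Theorem~\ref{thm:A} can be taken independent of the complexity.

\medskip
\emph{2.}\quad Liu's convergence theorem allows arbitrary F\o lner sequences in $\bbN$. A variation bound that is uniform in the coefficients cannot hold even for arbitrary nested intervals. Let $T$ exchange two points, let $f\circ T=-f\neq0$, and let $p(n)=\lfloor\alpha n\rfloor$ with $\alpha>0$ small. For $|n|<1/\alpha$, the function $f\circ T^{p(n)}$ equals $f$ if $n\geq0$ and $-f$ otherwise. Within this range, its averages over the nested intervals with endpoints $(-3)^j$ and $(-3)^{j+1}$ alternate between approximately $f/2$ and $-f/2$. The number of such jumps is unbounded as $\alpha\to0$, and a translation of $n$ moves the example into $\bbN$.

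\medskip
\emph{3.}\quad The times $N_j$ in Theorem~\ref{thm:A} do not depend on the point of $X$, and this is used in Proposition~\ref{prop:step}. The theorem therefore does not address almost everywhere convergence.
\end{rmks}

\end{document}
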